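\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand\del{\partial}
\newcommand\Om{\Omega}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\B{\mathfrak B}
\newcommand\E{\mathfrak E}
\newcommand\g{\mathfrak g}
\newcommand\f{\mathfrak f}
\newcommand\Man{\mathsf{Man}}
\newcommand\Ch{\mathsf{Ch}}
\newcommand\GC{\mathsf{GC}}
\newcommand\pq{\pi^{\Q}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hofib}{hofib}
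\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title{Exponential growth of the rational homotopy of $\Diff(S^{4})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\pi_{i}\Diff(S^{4})\otimes\Q$ is nonzero for every $i\geq 21$ and that its dimension grows at least exponentially in $i$. The classes are obtained by realizing Samelson products of automorphisms of the little $4$-discs operad by smooth disc bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we use automorphisms of the little discs operad to construct rational homotopy classes in the following space.

\begin{defn}
Let $\Diff_{\del}(D^{4})$ be the group of diffeomorphisms of the $4$-disc that are the identity near the boundary. The \emph{moduli space of $4$-discs} is its classifying space $\B=B\Diff_{\del}(D^{4})$.
\end{defn}

There is a homotopy equivalence $\Diff(S^{4})\simeq O(5)\times\Diff_{\del}(D^{4})$, and the four-dimensional Smale conjecture asserted that $\B$ is contractible. Watanabe disproved it \cite{watanabe, watanabe:add} by showing that $\pi_{m}\B\otimes \Q$ is at least as large as the space of trivalent graphs with $2m$ vertices modulo the IHX relation. That space is nonzero for $m=2,5,9$. As far as we know, it has remained open whether $\pi_{m}\B\otimes\Q$ is nonzero for infinitely many $m$.

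Operads suggest where to look for more classes. Dwyer and Hess identified the spaces of long knots and of string links in dimension $n\geq4$ with loop spaces of operadic mapping spaces \cite{dwyer-hess, dwyer-hess:links}, and Boavida de Brito and Weiss did the same for long embeddings of codimension at least three \cite{boavida-weiss}. In codimension zero one has only a comparison map, which we now describe.

\begin{defn}\label{defn:kappa}
Let $A_{k}$ be the group of derived automorphisms of the unital little $4$-discs operad $E_{4}$, truncated at arity $k$. For $j\geq2$, put
$$\g_{j}=\lim_{k}\,\big(\pi_{j}A_{k}\otimes\Q\big).$$
The Samelson product makes $\g$ a graded Lie algebra. The group $\Top(4)$ of homeomorphisms of $\R^{4}$ acts on $E_{4}$, which gives compatible maps $t:\Top(4)\to A_{k}$.

The Alexander trick trivializes every smooth disc bundle topologically, and comparison of tangent bundles then defines a map $\B\to\Om^{4}\big(\Top(4)/O(4)\big)$. Projecting the homology of this loop space to its indecomposables, we obtain for $m\geq1$ homomorphisms
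$$\mu:H_{m}(\B;\Q)\to\pi_{m+4}\Top(4)\otimes\Q,\qquad \kappa=t_{*}\mu:H_{m}(\B;\Q)\to\g_{m+4}.$$
An element of $\g_{m+4}$ is \emph{smoothly realizable} if it is the image under $\kappa$ of (the Hurewicz image of) an element of $\pi_{m}\B\otimes\Q$.
\end{defn}

The Lie algebra $\g$ is the homology of Kontsevich's graph complex \cite{ftw, fresse-willwacher}. It is known to be large thanks to classes that involve vertices of high valence, which Watanabe's construction does not reach. Our first result produces realizable classes of this kind from families of circles.

\begin{defn}\label{defn:circles}
Let $W$ be the complement of an open disc in $S^{1}\times S^{3}$. Let $\E$ be the space of those embeddings $S^{1}\times D^{3}\to W$ along which surgery yields a manifold diffeomorphic to $D^{4}$. Surgery defines a map $\E\to\B$, and a class in $H_{m}(\B;\Q)$ \emph{comes from circles} if it is in the image of $H_{m}(\E;\Q)$.
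\end{defn}

\begin{thm}\label{thm:bracket}
Suppose that $x\in H_{m}(\B;\Q)$ comes from circles, where $m\geq1$. Then the bracket $[\kappa(x),\sigma]$ is smoothly realizable for every $\sigma\in\g_{j}$ with $j\geq8$.
\end{thm}

The point is that $\sigma$ is an arbitrary class of operad automorphisms, not assumed to be realizable.

Let $\f$ be the free Lie algebra on generators $\sigma_{3},\sigma_{5},\sigma_{7},\dots$ of weights $3,5,7,\dots$, and let $f_{w}$ be the dimension of its weight $w$ part $\f_{w}$. We have $f_{w}\sim\rho^{w}/w$, where $\rho=1.3247\ldots$ is the real root of $x^{3}=x+1$. By theorems of Willwacher and Brown, $\f$ embeds in $\g$. Applying Theorem \ref{thm:bracket} to two of Watanabe's classes gives our main result.

\begin{thm}\label{thm:mainthm}
For every $w\geq5$,
\begin{align*}
\dim\pi_{2w+1}\Diff_{\del}(D^{4})\otimes\Q&\geq f_{w},\\
\dim\pi_{2w+4}\Diff_{\del}(D^{4})\otimes\Q&\geq f_{w}\qquad\text{if }w\neq8.
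\end{align*}
In particular, $\pi_{i}\Diff(S^{4})\otimes\Q\neq0$ for all $i\geq21$, and its dimension is at least $(1.15)^{i}$ for all sufficiently large $i$.
\end{thm}

\begin{cor}\label{cor:top}
The dimension of $\pi_{i}\Top(4)\otimes\Q$ is at least $(1.15)^{i}$ for all sufficiently large $i$. The Lie algebra $\pi_{*}\Top(4)\otimes\Q$ contains a free Lie algebra on two generators, of degrees $6$ and $16$.
\end{cor}

\begin{rmk}
The proof of Theorem \ref{thm:bracket} rests on the fact that embedding calculus converges for arcs in dimension four, the same fact that underlies the delooping of string links. It implies that the failure of convergence for diffeomorphisms of a $4$-manifold is unchanged when arcs are removed. This principle is due to Krannich and Kupers \cite{kk:disc}, building on Knudsen and Kupers \cite{knudsen-kupers}, and we need a version of it for the finite stages of the Taylor tower. In dimensions at least five, Krannich and Kupers show that the failure depends only on the tangential $2$-type. That theorem is not available in dimension four, and Proposition \ref{prop:surgery} is our substitute for it.

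The operation of section \ref{sec:action} is modelled on a bracket of disc bundles considered by X.~Chen, Koytcheff, and Kupers. Lin and Xie showed that Watanabe's classes are nontrivial in $\Top(4)$ \cite{lin-xie}. A different approach to graphs of higher valence, through Brunnian links, is being developed by Botvinnik and Watanabe \cite{botvinnik-watanabe:brunnian}.
\end{rmk}

\begin{rmk}
We do not prove that all of the graph homology in $\g$ is smoothly realizable. For instance, we realize $[\sigma_{3},\sigma_{5}]$, but we do not decide the case of $\sigma_{5}$.
\end{rmk}

\subsection{Structure of this article}
Section \ref{sec:models} collects the results that we quote: the structure of $\g$, embedding calculus in codimension zero, and Watanabe's bundles.

In section \ref{sec:fiberseq} we define a functor $\Psi$ on $4$-manifolds that receives the obstruction to smooth realizability, and we show that it is insensitive to the removal of arcs and points.

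Theorem \ref{thm:bracket} is proved in section \ref{sec:action}. Disc bundles act on the value at $D^{4}$ of any functor that is insensitive to the removal of a point. On $\g$ this action is the bracket, whereas bundles that come from circles act trivially on $\Psi$.

In section \ref{sec:knots} we use long knots to show that $\kappa$ detects Watanabe's classes. Theorem \ref{thm:mainthm} is deduced in section \ref{sec:growth}.

\subsection{Notation and conventions}
\begin{enumerate}
\item Homology has rational coefficients, and $\pq_{i}=\pi_{i}\otimes\Q$. We extend scalars to $\R$ when integrals are involved.
\item We write $D=D^{4}$, and $C\cong S^{3}\times[0,1]$ for a collar of $\del D$ in $D$. A \emph{disc bundle} is a smooth bundle $M\to B$ with structure group the diffeomorphisms of $D$ that fix $C$ pointwise. A \emph{framing} of it is a trivialization of the vertical tangent bundle that is standard on $B\times C$.
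\item Functors are functors of $\infty$-categories. We let $\Man$ denote the $\infty$-category of compact, oriented, smooth $4$-manifolds and spaces of orientation-preserving embeddings. Its space of morphisms $D\to V$ is equivalent to the oriented frame bundle $\Fr(V)$. Corners are rounded without comment.
\item Let $\Ch$ be the $\infty$-category of rational chain complexes. For a pointed space $X$, let $\lambda X\in\Ch$ be the suspension of the complex underlying Quillen's Lie model of the universal cover of the base component of $X$. Thus $H_{i}\lambda X=\pq_{i}X$ for $i\geq2$, and $H_{i}\lambda X=0$ otherwise.
\end{enumerate}

\section{Operadic models of $\Diff_{\del}(D^{4})$}\label{sec:models}

Nothing in this section is new. We state the results from the literature in the form in which we use them.

\subsection{The graph Lie algebra}
Let $\GC$ be Kontsevich's graph complex for even dimensions. It is spanned by connected graphs whose vertices have valence at least two, oriented by an ordering of the edges. The differential splits vertices, and the bracket inserts one graph into the vertices of another. A graph with $v$ vertices and $e$ edges has \emph{loop order} $g=e-v+1$, and we put $p=2(v-1)-e$. Let $H^{p}_{g}$ be the corresponding summand of the homology of $\GC$.

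\begin{thm}[Fresse--Turchin--Willwacher \cite{ftw}, Fresse--Willwacher \cite{fresse-willwacher}]\label{thm:ftw}
For $j\geq2$, the vector spaces $\pq_{j}A_{k}$ are finite-dimensional, and there is an isomorphism, compatible with the Lie brackets,
$$\g_{j}\cong\bigoplus_{2g-p=j}H^{p}_{g}.$$
\end{thm}

\begin{thm}\label{thm:graphs}
The groups $H^{p}_{g}$ have the following properties.
\begin{enumerate}
\item \cite{willwacher} In loop order one, a basis is given by the polygons $L_{n}\in H^{n-2}_{1}$ with $n\equiv1\pmod 4$. If $g\geq2$, then $H^{p}_{g}=0$ unless $0\leq p\leq g-3$.
\item \cite{willwacher, brown} There is an injection of Lie algebras $\f\to\bigoplus_{g}H^{0}_{g}$ taking weight to loop order.
\item \cite{barnatan-mckay, kwz} For $2\leq g\leq7$, the only nonzero groups are $H^{0}_{3}$, $H^{0}_{5}$, $H^{3}_{6}$, and $H^{0}_{7}$. Each has dimension one.
\item \cite{kwz} There is a spectral sequence of Lie algebras whose first page is the sum of the groups $H^{p}_{g}$ other than $\Q L_{1}$, with $d_{1}=\pm[L_{1},-]$. The differential $d_{r}$ changes $(g,p)$ to $(g+r,\,p-2r+1)$. The last page vanishes in loop orders $g\geq3$.
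\end{enumerate}
\end{thm}

The spectral sequence in (4) comes from deforming the differential by the derivation $[L_{1},-]$, which adds an edge, and filtering by loop order. It follows from (1) and (3) that every $\g_{j}$ is finite-dimensional, and that
\begin{equation}\label{eqn:low}
\g_{3}=\Q L_{1},\qquad\g_{6}=\Q\sigma_{3},\qquad\g_{7}=0,\qquad\g_{9}=\Q\tau,
\end{equation}
where $\tau$ is a generator of $H^{3}_{6}$.

\subsection{Embedding calculus in codimension zero}
For $V\in\Man$, let
$$G(V)=\Diff_{\del}(V)=\Emb_{\del}(V,V),\qquad G_{k}(V)=T_{k}\Emb_{\del}(V,V),$$
both based at the identity. Recall from \cite{weiss} that $G_{k}(V)$ is the homotopy limit of $\Emb_{\del}(U,V)$ over the poset $\mathcal O_{k}(V)$ of open sets $U$ that are disjoint unions of a collar and at most $k$ open discs. The space $G_{1}(V)$ is the space of fiberwise invertible bundle maps $TV\to TV$ that are the identity over $\del V$. Let $\overline G_{k}$ be the homotopy fiber of $G_{k}\to G_{1}$.

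In the next statement, the fiber sequence and the contractibility are theorems of Boavida de Brito and Weiss \cite{boavida-weiss}. The compatibility with gluing and the extension to topological manifolds are due to Krannich and Kupers \cite{kk:foundations}.

\begin{thm}\label{thm:calculus}
Let $k\geq1$. The following statements hold compatibly as $k$ varies.
\begin{enumerate}
\item Extension by the identity makes $G\to G_{k}$ a natural transformation of functors on $\Man$. More generally, if $V'=V\cup h$ is obtained by gluing a bordism $h$ to $V$, then extension by the identity on embeddings is compatible with maps
$$T_{k}\Emb_{\del}(U,V)\to T_{k}\Emb_{\del}(U\cup h,V'),$$
natural in the open set $U\supset\del V$.
\item The functor $\overline G_{k}$ extends to compact topological $4$-manifolds and their collared embeddings, where it fits into a natural fiber sequence
$$\overline G_{k}(V)\to P_{k}(V)\to P^{\mathrm{loc}}_{k}(V).$$
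Here $P_{k}(V)$ is the space of self-maps of the $k$-truncated configuration category of $V$, and $P^{\mathrm{loc}}_{k}(V)$ is the space of bundle self-maps of the principal $A_{k}$-bundle associated by $t$ to the tangent microbundle of $V$. Both are taken relative to $\del V$.
\item The space $P_{k}(D)$ is contractible.
\item Under the resulting equivalence $G_{k}(D)\simeq\Om^{5}\big(A_{k}/O(4)\big)$, the map $G(D)\to G_{k}(D)$ is obtained by looping
$$\B\to\Om^{4}\big(\Top(4)/O(4)\big)\to\Om^{4}\big(A_{k}/O(4)\big).$$
\end{enumerate}
\end{thm}

In particular, $\lim_{k}\pq_{i}G_{k}(D)=\g_{i+5}$ for $i\geq1$, and the map to this group from $\pq_{i}G(D)=\pq_{i+1}\B$ is $\kappa$.

\begin{thm}[Goodwillie--Klein--Weiss \cite{goodwillie-weiss, goodwillie-klein}]\label{thm:gkw}
Let $U\subset V$ be an open set obtained from a collar of $\del V$ by attaching finitely many handles of index at most one. The connectivity of $\Emb_{\del}(U,V)\to T_{l}\Emb_{\del}(U,V)$ tends to infinity with $l$, uniformly in $U$.
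\end{thm}

\subsection{Watanabe's bundles}\label{sec:watanabe}
Let $M\to B$ be a framed disc bundle over a manifold. Extend each fiber by $\R^{4}\smallsetminus D$, and form the fiberwise compactified configuration spaces, in which points may collide or escape to infinity. On the boundary of the two-point space, the framing and the Euclidean end define a Gauss map to $S^{3}$. A \emph{propagator} is a closed $3$-form on the two-point space, symmetric in the two points, whose restriction to the boundary is the pullback of the unit volume form of $S^{3}$. Propagators exist, and any two extend to a propagator over $B\times[0,1]$.

For a graph $\Gamma$, let $I(\Gamma)$ be the form on $B$ obtained by multiplying one propagator for each edge and integrating over the positions of the vertices. It is taken to be zero if some edge joins a vertex to itself. Let $\mathcal A_{m}$ be the space spanned by connected trivalent graphs with $2m$ vertices, oriented as in $\GC$, modulo the IHX relation. When $B$ is closed, oriented, and $m$-dimensional, \emph{Kontsevich's invariant} \cite{kontsevich} is
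$$z(M)=\sum_{\Gamma}\frac{[\Gamma]}{|\Aut\Gamma|}\int_{B}I(\Gamma)\in\mathcal A_{m}.$$
The space of framings of $D$ is $\Om^{4}SO(4)$, whose homotopy groups are all finite, so $z$ defines a linear map on $\pq_{m}\B$ for $m\geq2$.

\begin{thm}[Watanabe \cite{watanabe, watanabe:add}, Botvinnik--Watanabe \cite{botvinnik-watanabe}]\label{thm:watanabe}
For $m=2$ and $m=5$, there is a class $x_{m}\in\pq_{m}\B$ with $z(x_{m})\neq0$ whose Hurewicz image comes from circles.
\end{thm}

In more detail, Watanabe associates to a trivalent graph $\Gamma$ a disc bundle over a closed manifold whose homology class is spherical and whose Kontsevich invariant is a nonzero multiple of $[\Gamma]$. The spaces $\mathcal A_{2}$ and $\mathcal A_{5}$ are one-dimensional. Botvinnik and Watanabe show that this bundle is obtained from the trivial one by surgery on a family of framed Hopf links $S^{1}\sqcup S^{2}\subset D$ in which the $2$-sphere is constant. Surgery on that sphere turns $D$ into the manifold $W$ of Definition \ref{defn:circles}.

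\section{Fiber sequences}\label{sec:fiberseq}

We now isolate the obstruction to smooth realizability. Put
$$S_{k}(V)=\hofib\big(G(V)\to G_{k}(V)\big).$$

\begin{defn}
An embedding $V\to V'$ in $\Man$ is \emph{thin} if $V'$ is obtained from $V$ by attaching handles of index $3$ and $4$. Equivalently, $V$ is obtained from $V'$ by successively removing neighborhoods of points and of neat arcs.
\end{defn}

For example, $C\to D$ and $D\to S^{4}$ are thin. The analogue of the next lemma for $k=\infty$ is in \cite{kk:disc}. We need the version for towers because rationalization does not commute with their limits.

\begin{lem}\label{lem:pro}
Let $V'=V\cup h$, where $h$ is a handle of index $3$ or $4$. The map of towers $G_{k}(V)\to G_{k}(V')$ factors through a tower $Q_{k}$ with the following properties.
\begin{enumerate}
\item There is a fiber sequence $G_{k}(V)\to Q_{k}\to\Emb_{\del}(h,V')$, which receives a map from the fiber sequence $G(V)\to G(V')\to\Emb_{\del}(h,V')$.
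\item The map $Q_{k}\to G_{k}(V')$ induces a pro-isomorphism on each homotopy group.
\end{enumerate}
Consequently, every thin embedding $V\to V'$ induces pro-isomorphisms
$$\{\pi_{i}S_{k}(V)\}_{k}\to\{\pi_{i}S_{k}(V')\}_{k},\qquad i\geq2.$$
\end{lem}

\begin{proof}
The handle $h$ is a tubular neighborhood in $V'$ of a neat arc or of an interior point. Put
$$Q_{k}=\holim_{U\in\mathcal O_{k}(V)}\Emb_{\del}(U\cup h,V'),\qquad Q_{k,l}=\holim_{U\in\mathcal O_{k}(V)}T_{l}\Emb_{\del}(U\cup h,V').$$
Isotopy extension gives fiber sequences
$$\Emb_{\del}(U,V)\to\Emb_{\del}(U\cup h,V')\to\Emb_{\del}(h,V').$$
The last term does not depend on $U$, so taking homotopy limits proves (1).

The functor $U\mapsto T_{l}\Emb_{\del}(U\cup h,V')$ is polynomial of degree at most $l$. Hence $G_{l}(V')\to Q_{k,l}$ is an equivalence for $l\leq k$. This defines the map $Q_{k}\to Q_{k,k}\simeq G_{k}(V')$, and Theorem \ref{thm:calculus}(1) shows that it factors the given one.

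Fix $k$ and $i$. Each $U\cup h$ is built from a collar of $\del V'$ by handles of index at most one. The functor $T_{k}$ lowers connectivity by a bounded amount, since its layers are section spaces over finite-dimensional complexes. By Theorem \ref{thm:gkw}, the map $\pi_{i}Q_{k}\to\pi_{i}Q_{k,l}$ is therefore an isomorphism for large $l\geq k$. The composite
$$\pi_{i}G_{l}(V')\cong\pi_{i}Q_{l,l}\to\pi_{i}Q_{k,l}\cong\pi_{i}Q_{k}$$
is then inverse to the map in (2), up to the structure maps of the two towers.

Finally, (1) gives $S_{k}(V)\simeq\hofib\big(G(V')\to Q_{k}\big)$. The last assertion follows from (2), the five lemma, and induction on the number of handles.
\end{proof}

\begin{defn}
Define functors $\Phi,\Psi:\Man\to\Ch$ by
$$\Phi(V)=\holim_{k}\lambda\Om G_{k}(V),\qquad\Psi(V)=\holim_{k}\lambda S_{k}(V),$$
and let $o:\Phi\to\Psi$ be induced by the maps $\Om G_{k}\to S_{k}$.
\end{defn}

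\begin{prop}\label{prop:obstruction}
These functors have the following properties.
\begin{enumerate}
\item $\Psi$ sends thin embeddings to equivalences.
\item $\Phi$ sends $C\to D$ to an equivalence.
\item For $j\geq8$ we have $H_{j-6}\Phi(D)=\g_{j}$, and every element in the kernel of $o:\g_{j}\to H_{j-6}\Psi(D)$ is smoothly realizable.
\end{enumerate}
\end{prop}

\begin{proof}
Pro-isomorphisms are preserved by $-\otimes\Q$ and induce isomorphisms on $\lim$ and $\lim^{1}$. Thus (1) follows from Lemma \ref{lem:pro}.

For (2), the fiber sequence of Lemma \ref{lem:pro}(1) is $G_{k}(C)\to Q_{k}\to O(4)$. So $\pq_{i}G_{k}(C)\to\pq_{i}Q_{k}$ is bijective for $i\geq4$ and injective for $i=3$. Moreover, $G_{k}(C)\to G_{k}(D)$ has a section up to homotopy, induced by an embedding $D\to C$. By Lemma \ref{lem:pro}(2), it therefore induces a pro-isomorphism on $\pq_{i}$ for all $i\geq3$, as required.

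The first claim in (3) holds because $\lim^{1}$ vanishes on towers of finite-dimensional vector spaces. Since $\g_{j}$ is finite-dimensional, we may choose $k$ such that $\g_{j}\to\pq_{j-5}G_{k}(D)$ is injective. If $o(\sigma)=0$, then the image of $\sigma$ in $\pq_{j-5}G_{k}(D)$ maps to zero in $\pq_{j-6}S_{k}(D)$, so it lifts to $\pq_{j-5}G(D)$. By the choice of $k$, this lift realizes $\sigma$.
\end{proof}

\section{The action of disc bundles}\label{sec:action}

This section contains the proof of Theorem \ref{thm:bracket}.

\subsection{Construction of the action}
Let $F:\Man\to\Ch$ be a functor that sends $C\to D$ to an equivalence. Write $\End F(D)$ for the space of self-maps of $F(D)$. It is the infinite loop space of the complex $\operatorname{Hom}\big(F(D),F(D)\big)$, so a class in its $n^{\text{th}}$ homology group determines an operator of degree $n$ on $H_{*}F(D)$.

Let $M\to B$ be a framed disc bundle. Attach an outer disc $D_{\infty}$ to each fiber, to obtain a sphere bundle $N=M\cup(B\times D_{\infty})$. The Alexander trick gives a fiberwise homeomorphism $N\cong B\times S^{4}$ that is standard on $B\times(C\cup D_{\infty})$.

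The framing assigns to each point of a fiber $M_{b}$ a morphism $D\to M_{b}$ in $\Man$, and therefore a self-map
$$F(D)\to F(M_{b})\xleftarrow{\simeq}F(C)\xrightarrow{\simeq}F(D).$$
This defines a map $M\to\End F(D)$. On $B\times C$ it is independent of $b$ and is the restriction of the corresponding map for the standard framed disc $D$. As $D$ is contractible, we obtain an extension
$$a_{F}:N\to\End F(D)$$
that is independent of $b$ on $B\times D_{\infty}$.

\begin{defn}
For $x\in H_{m}(B)$ with $m\geq1$, let
$$x_{F}:H_{n}F(D)\to H_{n+m+4}F(D)$$
be the operator determined by $(a_{F})_{*}\big(x\times[S^{4}]\big)$.
\end{defn}

The construction is functorial in $F$, so a natural transformation $F\to F'$ intertwines $x_{F}$ and $x_{F'}$.

\begin{rmk}\label{rmk:cap}
Any other extension over $B\times D_{\infty}$ that is independent of $b$ gives the same operator. Indeed, the difference of the two maps factors through the projection $N\to S^{4}$, which kills $x\times[S^{4}]$.
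\end{rmk}

\subsection{The action on $\Phi$}
Let $\overline\Phi=\holim_{k}\lambda\Om\overline G_{k}$. By Theorem \ref{thm:calculus}(2), this is a functor of topological manifolds. The spaces
$$G_{1}(D)\simeq\Om^{4}SO(4),\qquad G_{1}(C)\simeq\Om\map\big(S^{3},S^{3}\times SO(4)\big)$$
have no rational homotopy in degrees $\geq3$. Hence $\overline\Phi\to\Phi$ is an equivalence on $D$ and on $C$. The monoid of topological self-embeddings of $D$, which is equivalent to $\Top(4)$ by Kister's theorem, therefore acts on $\Phi(D)$.

\begin{lem}\label{lem:conj}
A class $\theta\in\pq_{n}\Top(4)$, with $n\geq2$, acts on $H_{*}\Phi(D)=\g_{\geq8}$ by $\sigma\mapsto\pm[t_{*}\theta,\sigma]$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:calculus}(2) and (3), the natural map $\Om P^{\mathrm{loc}}_{k}(D)\to\overline G_{k}(D)$ is an equivalence. The space of self-maps of $D$ relative to $\del D$ is contractible, so the natural inclusion of the gauge group $\map_{\del}(D,A_{k})=\Om^{4}A_{k}$ into $P^{\mathrm{loc}}_{k}(D)$ is also an equivalence.

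A self-embedding $h$ of $D$, with topological derivative $h':D\to\Top(4)$, sends a gauge transformation $u$ to
$$\big(t(h')\,u\,t(h')^{-1}\big)\circ h^{-1},$$
extended by the identity outside $h(D)$. Contracting $D$ deforms $h'$, continuously in $h$, to the constant map whose value is the element of $\Top(4)$ corresponding to $h$. The operator defined by $\theta$ is thus a sum of two terms.

The first comes from conjugation by $t_{*}\theta$, and is the Samelson product. The second comes from precomposition with an element of $\pq_{n}\Om^{4}S^{4}$. On homotopy groups of positive degree, it is given by composition with a suspension of an element of $\pq_{n+4}S^{4}$, and all such suspensions are zero.
\end{proof}

\begin{prop}\label{prop:bracket}
For a framed disc bundle $M\to B$ and $x\in H_{m}(B)$, we have $x_{\Phi}(\sigma)=\pm[\kappa(x),\sigma]$, where $\kappa$ is applied to the image of $x$ in $H_{m}(\B)$.
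\end{prop}

\begin{proof}
We may compute with $\overline\Phi$. The Alexander trick gives homeomorphisms $M_{b}\cong D$ that are the identity on $C$, so they induce the equivalences $\overline\Phi(M_{b})\simeq\overline\Phi(C)\simeq\overline\Phi(D)$ used above. Hence $a_{\overline\Phi}$ factors as
$$B\times S^{4}\to\Top(4)\to\End\overline\Phi(D),$$
where the first map compares the framing with the topological trivialization. The adjoint $B\to\Om^{4}\Top(4)$ of the first map lifts the map $B\to\Om^{4}\big(\Top(4)/O(4)\big)$ of Definition \ref{defn:kappa}. Since the homology suspension kills decomposables, the image of $x\times[S^{4}]$ in $H_{m+4}\Top(4)$ is the Hurewicz image of $\mu(x)$. Now apply Lemma \ref{lem:conj}.
\end{proof}

\subsection{The action on $\Psi$}
In this subsection $F:\Man\to\Ch$ is any functor that sends all thin embeddings to equivalences. The extra hypothesis allows us to use stable framings in place of framings, and then to work with $5$-manifolds.

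Put $R(V)=\map\big(F(S^{4}),F(V)\big)$. This functor sends thin embeddings to equivalences, and $SO(5)$ acts on it from the right. Regard $D$ as a hemisphere of $S^{4}$. Since $D\to S^{4}$ is thin, there is a natural $SO(4)$-equivariant map
$$\Fr(V)\to\map\big(F(D),F(V)\big)\simeq R(V).$$
It extends to a natural $SO(5)$-equivariant map $\Fr(V)\times_{SO(4)}SO(5)\to R(V)$. A \emph{stable framing} of $V$, by which we mean an oriented trivialization of $TV\oplus\R$, therefore determines a map
$$s:V\to R(V),$$
natural for embeddings that preserve stable framings. The boundary of a framed $5$-manifold is stably framed by means of the outward normal.

\begin{lem}\label{lem:fill}
Let $Z$ be $D^{5}$ or $S^{1}\times D^{4}$. For every family of framings of $Z$, the resulting family of maps $s:\del Z\to R(\del Z)$ extends to a family of maps $Z\to R(\del Z)$.
\end{lem}

\begin{proof}
First let $Z=D^{5}$. Then $\Fr(S^{4})=SO(5)$, and the frame $q\in SO(5)$ is sent to $F(q)\in R(S^{4})$. By equivariance, the map
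$$S^{4}\times SO(5)\cong\Fr(S^{4})\times_{SO(4)}SO(5)\to R(S^{4})$$
is $(y,q)\mapsto F(q)$, where $q$ is regarded as a frame of $\R^{5}=T_{y}S^{4}\oplus\R$. A framing of $D^{5}$ is a map $D^{5}\to SO(5)$, and applying $F$ to it gives the extension.

Now let $Z=S^{1}\times D^{4}$. For $\theta\in S^{1}$, let $J_{\theta}$ be the closed half-circle centered at $\theta$, and consider the framed $5$-disc $Z_{\theta}=J_{\theta}\times D^{4}$. The inclusion $J_{\theta}\times S^{3}\to\del Z_{\theta}$ is thin. The first case provides a map
$$\{\theta\}\times D^{4}\subset Z_{\theta}\to R(\del Z_{\theta})\xleftarrow{\simeq}R(J_{\theta}\times S^{3})\to R(\del Z),$$
which restricts to $s$ on $\{\theta\}\times S^{3}$ by naturality. These maps depend continuously on $\theta$ and on the framing, so they assemble to the desired extension.
\end{proof}

\begin{prop}\label{prop:surgery}
Let $M\to B$ be the disc bundle obtained by surgery from a map $B\to\E$, equipped with any framing. Then $x_{F}=0$ for all $x\in H_{m}(B)$ with $m\geq1$ and $m\neq3$.
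\end{prop}

\begin{proof}
All constructions are fiberwise over $B$, and we often omit $b$ from the notation. Let $H=S^{1}\times D^{3}$. The sphere $N$ bounds
$$Z=(S^{1}\times D^{4})\cup\big(H\times[0,1]\big)\cup(D^{2}\times D^{3}),$$
where $H\times\{0\}$ is glued along the given embedding in $W\subset S^{1}\times S^{3}$, and the $2$-handle is attached to $H\times\{1\}$. Since $N$ is simply connected, the core of $H$ generates the fundamental group of $S^{1}\times D^{4}$, and $Z$ is contractible. We can therefore choose a vertical framing of $Z$ that is independent of $b$ near the disc $C\cup D_{\infty}$. It determines a map
$$s:N\to R(N_{b})\simeq R(C).$$

\medskip
\noindent\emph{The map $s$ is nullhomotopic:} Let $Z_{0}$ be the union of the first two pieces of $Z$, let $Z_{1}$ be the middle piece, and let $Z_{2}$ be the union of the last two. These form trivial bundles over $B$, with fibers $S^{1}\times D^{4}$, $S^{1}\times D^{4}$, and $D^{5}$, respectively. Put $P=\del H\times[0,1]$ and
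\begin{align*}
V&=\big((S^{1}\times S^{3})\smallsetminus\operatorname{int}H\big)\cup P,& H^{-}&=\big(H\times\{0\}\big)\cup P,\\
Y&=P\cup(D^{2}\times S^{2}),& H^{+}&=P\cup\big(H\times\{1\}\big).
\end{align*}
We then have decompositions of stably framed manifolds
$$N=V\cup_{P}Y,\quad\del Z_{0}=V\cup_{P}H^{+},\quad\del Z_{1}=H^{-}\cup_{P}H^{+},\quad\del Z_{2}=H^{-}\cup_{P}Y.$$

Consider the diagram formed by the eight manifolds $P,V,Y,H^{\pm},\del Z_{0},\del Z_{1},\del Z_{2}$ and the inclusions between them. Relative to its boundary, $H$ consists of a $3$-handle and a $4$-handle. Hence the inclusions
$$P\to H^{\pm},\qquad P\to\del Z_{1},\qquad V\to\del Z_{0},\qquad Y\to\del Z_{2}$$
are thin. This says precisely that, after applying $R$, the diagram is the left Kan extension of its part $R(V)\leftarrow R(P)\to R(Y)$. The cocone from this part to $R(N)$ therefore extends, uniquely up to contractible choice, to the whole diagram.

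Let $Z'$ be the abstract union $Z_{0}\cup_{H^{+}}Z_{1}\cup_{H^{-}}Z_{2}$, in which the three pieces have disjoint interiors. It is the homotopy colimit of our diagram of manifolds after each $\del Z_{i}$ is replaced by $Z_{i}$, and it contains $N=V\cup_{P}Y$. The maps $s$, together with their extensions $Z_{i}\to R(\del Z_{i})$ from Lemma \ref{lem:fill}, thus define a map $Z'\to R(N)$ that extends $s:N\to R(N)$.

The inclusions $H^{+}\to Z_{0}$ and $H^{\pm}\to Z_{1}$ are homotopy equivalences, so $Z'\simeq Z_{2}$ is contractible. Hence the map $s$ on the total space $N$ factors through $B$ up to homotopy. It is constant along the section given by a point of $D_{\infty}$, so it is nullhomotopic.

\medskip
\noindent\emph{Comparison of framings:} On $M$, the stabilization of the given framing differs from the stable framing induced by $Z$ by a map $q:M\to SO(5)$. The restriction of $q$ to $C$ is independent of $b$. It is nullhomotopic, as it extends over any fiber $M_{b}$. Extend $q$ over $B\times D_{\infty}$, independently of $b$.

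Under the equivalence $R(C)\simeq\End F(D)$, the map $s\cdot q$ agrees with $a_{F}$ on $M$, and it is independent of $b$ on $B\times D_{\infty}$. By Remark \ref{rmk:cap}, it can be used to compute $x_{F}$. Since $s$ is nullhomotopic, $s\cdot q$ factors up to homotopy through $q:N\to SO(5)$.

It remains to see that $q_{*}\big(x\times[S^{4}]\big)=0$. The map $q$ is constant along a section of $B\times D_{\infty}$, so it factors through the suspension $\Sigma^{4}B_{+}$, and the class in question is primitive. The primitive rational homology of $SO(5)$ lies in degrees $3$ and $7$, and $m+4$ is neither of these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bracket}]
If $m=3$, then $\kappa(x)\in\g_{7}=0$, and there is nothing to prove. Suppose that $m\neq3$.

Let $B$ be the space of points of $\E$ together with a framing of the resulting disc. The fibers of $B\to\E$ are equivalent to $\Om^{4}SO(4)$, which has finitely many components, all rationally acyclic. Hence $H_{m}(B)\to H_{m}(\E)$ is onto, and we may regard $x$ as a class in $H_{m}(B)$.

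By Proposition \ref{prop:obstruction}(1) and (2), the operators $x_{\Phi}$ and $x_{\Psi}$ are defined. Propositions \ref{prop:bracket} and \ref{prop:surgery} give
$$\pm\, o\big([\kappa(x),\sigma]\big)=o\big(x_{\Phi}(\sigma)\big)=x_{\Psi}\big(o(\sigma)\big)=0.$$
By Proposition \ref{prop:obstruction}(3), the class $[\kappa(x),\sigma]$ is smoothly realizable.
\end{proof}

\section{Detection by long knots}\label{sec:knots}

To apply Theorem \ref{thm:bracket}, we must know that $\kappa$ does not vanish on Watanabe's classes.

\begin{prop}\label{prop:detect}
Let $x\in\pq_{m}\B$, with $m\geq2$. If $\kappa(x)=0$, then $z(x)=0$.
\end{prop}

The idea is to move the bundle around a meridian sphere of a straight line. This produces a family of long knots, which depends only on $\kappa(x)$ and whose Bott--Taubes integrals recover $z(x)$. It is a geometric counterpart of the map that adds a hair to a graph, studied by Turchin and Willwacher \cite{turchin-willwacher}, and it is close to the scanning of Budney and Gabai \cite{budney-gabai}.

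\subsection{Graphs on a line}
A \emph{line graph} has $k\geq1$ ordered external vertices of valence at least one, $l\geq0$ internal vertices of valence at least three, and $e$ edges. Each component must contain an external vertex, and edges joining a vertex to itself are allowed. An orientation is an ordering of the edges up to even permutations. Note that
\begin{equation}\label{eqn:valence}
2e\geq3l+k.
\end{equation}
Let $\mathcal L$ be the complex spanned by oriented line graphs, graded by $3e-4l-k$. Its differential is $\delta=\delta'+\delta''$. Here $\delta'$ splits an external vertex into two consecutive external vertices, and $\delta''$ splits off a new internal vertex from any vertex, joining the two by a new edge. This is the dual of the usual graph complex for long knots; see \cite{ccl, turchin}.

Let $\mathcal H^{k}\subset\mathcal L$ be spanned by the antisymmetrizations, over the orderings of the external vertices, of the graphs with $k$ external vertices that are all univalent. It is a subcomplex. In a graph of $\mathcal H^{1}$, the edge at the external vertex is called the \emph{hair}.

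Define $\iota:\mathcal H^{1}\to\mathcal A_{m}$ as follows. If deleting the hair, placed first among the edges, leaves a trivalent graph with $2m$ vertices, then $\iota$ gives the class of that graph. Otherwise it gives zero.

\begin{lem}\label{lem:hair}
If $c\in\mathcal H^{1}$ is a boundary in $\mathcal L$, then $\iota(c)=0$.
\end{lem}

\begin{proof}
The inclusion $\bigoplus_{k}\mathcal H^{k}\to\mathcal L$ is a quasi-isomorphism; this is the Hodge decomposition \cite{turchin}. To recall the reason, detach all half-edges from the external vertices of a line graph. The ways of reattaching them are the ordered partitions of the set of these half-edges. Under $\delta'$ these form the cellular chain complex of a permutohedron, whose homology is spanned by the average of its vertices. Taking coinvariants under graph automorphisms shows that the inclusion is an isomorphism on $\delta'$-homology. Now filter by $k$, noting that $\mathcal L$ splits into finite-dimensional subcomplexes according to the value of $e-l$.

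Thus $c=\delta c'$ with $c'\in\mathcal H^{1}$. Only two kinds of graph in $c'$ can contribute to $\iota\delta c'$. In the first, the hair is attached to a $5$-valent vertex and the other internal vertices are trivalent. The contribution is twice an IHX relation, since the hair may follow either of the two new vertices. In the second, the hair is attached to a $4$-valent vertex, one other vertex is $4$-valent, and the remaining internal vertices are trivalent. The contribution is the IHX relation at that other vertex.
\end{proof}

\subsection{Integrals along a line}
Let $V_{0}\cong S^{2}\times D^{2}$ be the complement in $D$ of a tubular neighborhood of a vertical diameter. A framed $V_{0}$-bundle, trivialized near the boundary, gives a framed disc bundle whose extended fibers contain a vertical line. Along this line, the bundle and the framing are standard.

For a line graph $\Gamma$, define $I(\Gamma)$ as in section \ref{sec:watanabe}, with the external vertices lying in order on the line. These are the integrals of Bott and Taubes \cite{bott-taubes}. Put
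$$\mathcal Z=\sum_{\Gamma}\frac{I(\Gamma)\otimes\Gamma}{|\Aut\Gamma|}.$$

\begin{lem}\label{lem:stokes}
With the usual signs, $(d+\delta)\mathcal Z=0$.
\end{lem}

\begin{proof}
This is the standard application of Stokes' formula \cite{kontsevich, bott-taubes, ccl}. The collision of two consecutive external vertices that are not joined by an edge gives $\delta'$. The collapse of a single edge with an internal endpoint gives $\delta''$.

Every other face is a product, thanks to the framing and the straightness of the line. One factor is a fixed space of configurations in $\R^{4}$, and it suffices to show that the integral over this factor vanishes. For a collapse involving at most one external vertex, this is Kontsevich's vanishing lemma.

Consider a collapsing subgraph with $k\geq2$ external vertices, $l$ internal vertices, and $e$ edges, other than two vertices without an edge. The factor has dimension $4l+k-2$. If the subgraph has an isolated vertex, or an internal vertex with only one neighbor, the integrand is pulled back from a space of smaller dimension. If it has a bivalent internal vertex with two neighbors, reflecting that vertex in their midpoint changes the sign of the integral. Otherwise \eqref{eqn:valence} holds, and the degree $3e$ of the integrand exceeds the dimension.

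Finally, suppose that $l$ internal and $k$ external vertices escape to infinity. The factor has dimension $4l+k-1$. The edges incident to these vertices satisfy \eqref{eqn:valence}, so again the degree exceeds the dimension.
\end{proof}

Applying the lemma over $B\times[0,1]$ shows that the cohomology class of $\mathcal Z$ does not depend on the propagator. Thus $\mathcal Z$ is a characteristic class of framed $V_{0}$-bundles, with values in $H_{*}\mathcal L$.

\subsection{The meridian family}
Let $e_{u}:D\to V_{0}$, for $u\in S^{2}$, be the translates of a small disc along a meridian sphere. Given a framed disc bundle $M\to S^{m}$, we implant $M$ along $e_{u}$ to obtain a framed $V_{0}$-bundle $M^{\circ}\to S^{2}\times S^{m}$. Let
$$\zeta(M)=\int_{S^{2}\times S^{m}}\mathcal Z\in H_{m+2}\mathcal L.$$

\begin{lem}\label{lem:compute}
The class $\zeta(M)$ is represented by a cycle $c\in\mathcal H^{1}$ with $\iota(c)=\pm2m\,z(M)$.
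\end{lem}

\begin{proof}
Translations and dilations preserve the Gauss map at infinity. We may therefore keep $M$ and its propagator fixed, with $D$ the unit disc, and move the line instead. Then $\zeta(M)$ is the integral over $S^{m}$ and over the vertical lines $\ell_{y}=\{y\}\times\R$ with $y\in\R^{3}$ and $|y|=2$.

Apply Stokes' formula to the configurations whose external vertices lie on a line $\ell_{y}$ with $|y|\geq2$. To compactify this space, record $y$ by an auxiliary vertex at $(2y,0)$. This vertex carries no edges, so collisions with it contribute nothing, for dimension reasons. As in Lemma \ref{lem:stokes}, the remaining faces with $2<|y|<\infty$ contribute a $\delta$-boundary. Hence $\zeta(M)$ is represented by the sum $c$ of the integrals over the faces with $|y|=\infty$.

On such a face, a set $S$ of internal vertices stays at finite distance, while all other vertices escape on the scale of $|y|$. If $S$ is empty, the integrand does not depend on the point of $S^{m}$, and the integral vanishes. Otherwise the integral is the product of $\int_{S^{m}}I(\Gamma_{S})$, where $\Gamma_{S}$ is the subgraph spanned by $S$, and a Euclidean integral for $\Gamma/S$. In the latter, the collapsed vertex is at the origin, and $|y|=1$.

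Suppose that $\Gamma/S$ has $k$ external vertices and $l$ further internal vertices, and that the collapsed vertex has valence $r$. We have $r\geq1$, since every component of $\Gamma$ meets the line. The Euclidean integral is over a space of dimension $4l+k+2$, and its integrand has degree at least $\frac32(3l+k+r)$. It therefore vanishes unless $l+k+3r\leq4$, that is, unless $l=0$ and $k=r=1$. In that case it is the degree of the radial projection $S^{2}\times\R\to S^{3}$, which is $\pm1$.

It follows that, up to a global sign,
$$c=\sum_{\Gamma\in\mathcal H^{1}}\frac{\Gamma}{|\Aut\Gamma|}\int_{S^{m}}I(\Gamma\smallsetminus\text{hair}).$$
A hair can be attached to each of the $2m$ vertices of a trivalent graph, so $\iota(c)=\pm2m\,z(M)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:detect}]
The embedding $V_{0}\to D$ is thin. By Lemma \ref{lem:pro}, we can choose $k$ so that the kernel of $\pi_{m+1}S_{k}(V_{0})\to\pi_{m+1}S_{k}(D)$ maps to zero in $\pi_{m+1}S_{1}(V_{0})$, and hence in $\pi_{m+1}G(V_{0})$.

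Since $\kappa(x)=0$, a nonzero multiple of $x$ is represented by a framed disc bundle $M\to S^{m}$ whose clutching function lifts to a map $\varphi:S^{m-1}\to S_{k}(D)$. The embeddings $e_{u}$ turn $\varphi$ into a map
$$S^{2}_{+}\wedge S^{m-1}\simeq S^{m-1}\vee S^{m+1}\to S_{k}(V_{0}).$$
We choose the splitting so that the projection to $S^{m-1}$ is null on $S^{m+1}$. The family $e_{u}$ is nullhomotopic as a family of embeddings in $D$, so the restriction of our map to $S^{m+1}$ vanishes in $S_{k}(D)$. By the choice of $k$, it vanishes in $G(V_{0})$. As an unframed $V_{0}$-bundle, $M^{\circ}$ is therefore pulled back from its restriction to $\{u_{0}\}\times S^{m}$.

Let $T\to S^{m}$ be the space of fiberwise framings of that restriction. The framed bundle $M^{\circ}$ is pulled back along a map $S^{2}\times S^{m}\to T$, which lifts to the universal cover $\widetilde T$ of a component of $T$ containing a section. The fiber $\map_{\del}\big(S^{2}\times D^{2},SO(4)\big)$ of $T\to S^{m}$ has no rational homotopy above degree one. Hence $\widetilde T\to S^{m}$ is a rational equivalence, and $H_{m+2}(\widetilde T)=0$.

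We conclude that $\zeta(M)=0$. Lemmas \ref{lem:hair} and \ref{lem:compute} now give $z(M)=0$.
\end{proof}

\section{Exponential growth}\label{sec:growth}

The classes of odd degree in Theorem \ref{thm:mainthm} come directly from the freeness of $\f$. For those of even degree we use the spectral sequence of Theorem \ref{thm:graphs}(4), and we need to know that its first differential vanishes. There is a combinatorial proof of this, due to \v Zivkovi\'c \cite{zivkovic}. In the range that we need, it also follows quickly from the preceding sections.

\begin{lem}\label{lem:euler}
If $j\geq8$, then $[L_{1},\g_{j}]=0$.
\end{lem}

\begin{proof}
Write $S^{4}$ as the union of two discs $D_{+}$ and $D_{-}$ that overlap in a common collar $C$. By Proposition \ref{prop:obstruction}(2), both maps $\Phi(C)\to\Phi(D_{\pm})$ are equivalences. A framing of $D_{-}$ gives a map $S^{3}\to\Fr(C)$ that is nullhomotopic in $\Fr(D_{-})$. The induced map $S^{3}\to\map\big(\Phi(D),\Phi(C)\big)$ is therefore nullhomotopic.

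The composite $S^{3}\to\Fr(C)\to\Fr(D_{+})\simeq SO(4)$ is the clutching function $\epsilon$ of $TS^{4}$. So $\epsilon$ acts by zero on $H_{*}\Phi(D)$, and $[t_{*}\epsilon,\g_{j}]=0$ by Lemma \ref{lem:conj}. The evaluation map $SO(4)\to S^{3}$ factors through the action of $A_{k}$ on $E_{4}(2)\simeq S^{3}$, and it sends $\epsilon$ to a map of degree $\pm2$. By \eqref{eqn:low}, the class $t_{*}\epsilon$ is thus a nonzero multiple of $L_{1}$.
\end{proof}

\begin{lem}\label{lem:injective}
The map $[\sigma_{3},-]$ is injective on $\f_{w}$ for $w\neq3$, and the map $[\tau,-]$ is injective on $\f_{w}$ for $w\neq8$.
\end{lem}

\begin{proof}
In a free Lie algebra, a nonzero element commutes only with its own multiples. This proves the first claim.

For the second, consider the spectral sequence of Theorem \ref{thm:graphs}(4). Every element of $H^{0}_{g}$ is a permanent cycle, by Theorem \ref{thm:graphs}(1). The nonzero class $[\sigma_{3},\sigma_{5}]\in H^{0}_{8}$ must therefore be hit by some $d_{r}$, whose source is a subquotient of $H^{2r-1}_{8-r}$. By Theorem \ref{thm:graphs}(1) and (3), this group is zero unless $r=2$; for $r=7$, note that $15\not\equiv1\pmod4$. After rescaling $\tau$, we have $d_{2}\tau=[\sigma_{3},\sigma_{5}]$.

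Let $\sigma\in\f_{w}$ satisfy $[\tau,\sigma]=0$. On the second page,
$$\big[[\sigma_{3},\sigma_{5}],\sigma\big]=d_{2}[\tau,\sigma]=0.$$
By Lemma \ref{lem:euler}, the differential $d_{1}:H^{1}_{w+7}\to H^{0}_{w+8}$ is zero, so this identity already holds in $\f$. Hence $\sigma$ is a multiple of $[\sigma_{3},\sigma_{5}]$, and it is zero if $w\neq8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mainthm}]
By Proposition \ref{prop:detect}, the classes $x_{2}$ and $x_{5}$ of Theorem \ref{thm:watanabe} have nonzero images in $\g_{6}$ and $\g_{9}$. By \eqref{eqn:low}, we may rescale them so that $\kappa(x_{2})=\sigma_{3}$ and $\kappa(x_{5})=\tau$.

Let $w\geq5$. Since $\f_{w}\subset\g_{2w}$, Theorem \ref{thm:bracket} shows that the subspaces
$$[\sigma_{3},\f_{w}]\subset\g_{2w+6}\qquad\text{and}\qquad[\tau,\f_{w}]\subset\g_{2w+9}$$
lie in the images of $\pq_{2w+1}\Diff_{\del}(D^{4})$ and $\pq_{2w+4}\Diff_{\del}(D^{4})$, respectively. The two inequalities follow from Lemma \ref{lem:injective}.

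We have $f_{w}\geq1$ for all $w\geq7$, because of the elements $\sigma_{w}$ for odd $w$ and $[\sigma_{3},\sigma_{w-3}]$ for even $w$. This gives nonzero groups in all odd degrees $i\geq15$ and all even degrees $i\geq22$.

Finally, the enveloping algebra of $\f$ has Poincar\'e series
$$\prod_{w}(1-y^{w})^{-f_{w}}=\frac{1-y^{2}}{1-y^{2}-y^{3}}.$$
Taking logarithms and applying M\"obius inversion gives $f_{w}\sim\rho^{w}/w$. The growth estimate follows, since $\sqrt\rho>1.15$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
The map $\kappa$ factors through the homomorphism of Lie algebras $t_{*}:\pq_{*}\Top(4)\to\g$. So $\pq_{i+5}\Top(4)$ satisfies the lower bounds just proved for $\pq_{i}\Diff_{\del}(D^{4})$.

The image of $t_{*}$ contains $\sigma_{3}\in\g_{6}$ and $[\sigma_{3},\sigma_{5}]\in\g_{16}$. By the Shirshov--Witt theorem, these two elements freely generate a subalgebra of $\f$. Any two lifts of them therefore freely generate a subalgebra of $\pq_{*}\Top(4)$.
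\end{proof}

\begin{thebibliography}{99}

\bibitem{barnatan-mckay} D.~Bar-Natan and B.~McKay, \emph{Graph cohomology -- an overview and some computations}, manuscript, 2001.

\bibitem{boavida-weiss} P.~Boavida de Brito and M.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. \textbf{11} (2018), 65--143.

\bibitem{bott-taubes} R.~Bott and C.~Taubes, \emph{On the self-linking of knots}, J. Math. Phys. \textbf{35} (1994), 5247--5287.

\bibitem{botvinnik-watanabe} B.~Botvinnik and T.~Watanabe, \emph{Families of diffeomorphisms and concordances detected by trivalent graphs}, J. Topol. \textbf{16} (2023), 207--233.

\bibitem{botvinnik-watanabe:brunnian} B.~Botvinnik and T.~Watanabe, \emph{Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.

\bibitem{brown} F.~Brown, \emph{Mixed Tate motives over $\mathbb Z$}, Ann. of Math. \textbf{175} (2012), 949--976.

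\bibitem{budney-gabai} R.~Budney and D.~Gabai, \emph{Knotted 3-balls in $S^{4}$}, arXiv:1912.09029.

\bibitem{ccl} A.~Cattaneo, P.~Cotta-Ramusino, and R.~Longoni, \emph{Configuration spaces and Vassiliev classes in any dimension}, Algebr. Geom. Topol. \textbf{2} (2002), 949--1000.

\bibitem{dwyer-hess} W.~Dwyer and K.~Hess, \emph{Long knots and maps between operads}, Geom. Topol. \textbf{16} (2012), 919--955.

\bibitem{dwyer-hess:links} W.~Dwyer and K.~Hess, \emph{A delooping of the space of string links}, arXiv preprint, 2015.

\bibitem{ftw} B.~Fresse, V.~Turchin, and T.~Willwacher, \emph{The rational homotopy of mapping spaces of $E_{n}$ operads}, arXiv:1703.06123.

\bibitem{fresse-willwacher} B.~Fresse and T.~Willwacher, \emph{Mapping spaces for dg Hopf cooperads and homotopy automorphisms of the rationalization of $E_{n}$-operads}, arXiv:2003.02939.

\bibitem{goodwillie-klein} T.~Goodwillie and J.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015), 651--674.

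\bibitem{goodwillie-weiss} T.~Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. \textbf{3} (1999), 103--118.

\bibitem{kwz} A.~Khoroshkin, T.~Willwacher, and M.~\v Zivkovi\'c, \emph{Differentials on graph complexes}, Adv. Math. \textbf{307} (2017), 1184--1214.

\bibitem{knudsen-kupers} B.~Knudsen and A.~Kupers, \emph{Embedding calculus and smooth structures}, Geom. Topol. \textbf{28} (2024), 353--392.

\bibitem{kontsevich} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994, 97--121.

\bibitem{kk:disc} M.~Krannich and A.~Kupers, \emph{The Disc-structure space}, Forum Math. Pi \textbf{12} (2024).

\bibitem{kk:foundations} M.~Krannich and A.~Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, arXiv:2408.10991.

\bibitem{lin-xie} J.~Lin and Y.~Xie, \emph{Configuration space integrals and formal smooth structures}, arXiv:2310.14156.

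\bibitem{turchin} V.~Turchin, \emph{Hodge-type decomposition in the homology of long knots}, J. Topol. \textbf{3} (2010), 487--534.

\bibitem{turchin-willwacher} V.~Turchin and T.~Willwacher, \emph{Relative (non-)formality of the little cubes operads and the algebraic Cerf lemma}, Amer. J. Math. \textbf{140} (2018), 277--316.

\bibitem{watanabe} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^{4})$}, arXiv:1812.02448.

\bibitem{watanabe:add} T.~Watanabe, \emph{Addendum to: Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^{4})$ (homological interpretation)}, arXiv:2109.01609.

\bibitem{weiss} M.~Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. \textbf{3} (1999), 67--101.

\bibitem{willwacher} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. \textbf{200} (2015), 671--760.

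\bibitem{zivkovic} M.~\v Zivkovi\'c, \emph{Differentials on graph complexes III: hairy graphs and deleting a vertex}, Lett. Math. Phys. \textbf{109} (2019).

\end{thebibliography}
\end{document}
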